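# Directed Shortest Paths with Real Weights in O(m (log log nr)³) Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic comparison–addition algorithm for exact single-source shortest paths in directed graphs with nonnegative real weights. It runs in $O(n+m(\log\log nr)^3)$ time, where $r$ is the ratio of the largest weight to the smallest positive weight. For $r\le 2^{\mathrm{polylog}\,n}$ this is $O(n+m(\log\log n)^3)$. The best previous bound for sparse directed graphs, even with real weights in $[1,n]$, was $O(n\sqrt{\log n}\,(\log\log n)^{1/4})$.

## 1. Introduction

We study single-source shortest paths (SSSP) in the comparison–addition model. Weights are nonnegative reals that may only be added and compared. Indices and counters are $O(\log n)$-bit words with the usual operations. Let $r$ be the ratio of the largest weight to the smallest positive weight, and let $\log x=\max(1,\log_2x)$.

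**Undirected graphs.** Pettie and Ramachandran [14] obtained $O(m\alpha(m,n)+n\log\log r)$ time. Duan, Mao, Shu and Yin [2] obtained $O(m\sqrt{\log n\log\log n})$ for every $r$. Kadria and Roditty [11] improved this to $O(m\sqrt{\log n}\,(\log\log n\,\log\log\log n)^{1/4})$. They asked for the true complexity of SSSP in this model, and for an extension to directed graphs. Gholami and Hajiaghayi [7] have since reached expected time $O(m+n\log\log\log n)$ on undirected graphs.

**Directed graphs.** Here progress has stopped near $\sqrt{\log n}$ per edge. The bounds for $m=O(n)$ are:

| Reference | Time |
|---|---|
| Dijkstra's algorithm | $O(n\log n)$ |
| Pettie, Ramachandran [14] | $O(n\log r)$ |
| Duan, Mao, Mao, Shu, Yin [3] | $O(n\log^{2/3}n)$ |
| Duan, Mao, Shu, Yin [4] | $O(n\sqrt{\log n\log\log n})$ |
| Grishin, Zabokritskiy [9] | $O(n\sqrt{\log n}\,(\log\log n)^{1/4})$ |
| **This paper** | $O(n(\log\log nr)^3)$ |

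The method behind the undirected $\log\log r$ bound provably does not extend. Pettie [13] showed that hierarchy-type algorithms need $\Omega(\min\{n\log r,n\log n\})$ operations on directed graphs.

> **Theorem 1.** Given a directed graph with $n$ vertices, $m$ edges, nonnegative real weights and a source, all distances and a shortest-path tree can be computed deterministically, in the comparison–addition model, in time
> $$O\big(n+m(\log\log nr)^3\big).$$

For every $r\le 2^{\mathrm{polylog}\,n}$, the cost per edge is $O((\log\log n)^3)$. For polynomial $r$ this is an exponential improvement on $\sqrt{\log n}$. On sparse graphs, Theorem 1 beats every earlier row of the table whenever
$$\log r=\omega((\log\log n)^3)\quad\text{and}\quad \log\log r=O((\log n)^{1/6}).$$

The parameter $r$ limits the magnitudes of the weights but not their precision. Path lengths may differ by arbitrarily small amounts, so rounding and applying an integer algorithm [17] does not solve the problem. Zero weights are allowed. Theorem 1 does not improve the worst case over completely unrestricted $r$; that remains open.

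### The idea

A radix heap [1] locates each tentative distance by halving an interval $H\approx\log(nr)$ times. Suppose the tentative distance of $v$ lies in the interval $I$ that is about to be halved. Search from $v$ along edges much shorter than $I$.

- If the search finishes, it orders what it found topologically. This order can replace almost all further halving.
- If the search finds a path with $H$ vertices, their distances all lie in $I$. They can pay for one heap entry, shared by the searches that run into each other.

A dichotomy of this kind underlies [3, 4]. Those algorithms search afresh at every recursion level, and balancing that cost against the heap cost gives about $\sqrt{\log n}$. We keep the searches from one level to the next, using two ingredients.

1. The threshold for "much shorter" changes at every level. We round it so that each vertex sees only $O(\log H)$ thresholds, while all vertices on a cycle of the search see the same one (Lemmas 2 and 7).
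2. Searches repeatedly take over parts of older search trees. A potential function bounds the takeovers by $O(\log H)$ per elementary search step (Lemma 10).

We also use several known ideas: topological processing of light edges (Hagerup [10], following Thorup [16]), path-based strong components [5], binary search over weight thresholds for strong components (Tarjan [15]), and dynamic trees of bounded size (Goldberg and Tarjan [8]).

## 2. Preliminaries

**Normal form.** Delete unreachable vertices and contract the strong components of the zero-weight subgraph. Drop loops and all but the lightest of parallel edges. We may assume that a positive edge remains.

Replace each vertex by a directed path of zero-weight edges, with one path vertex per incident edge and the incoming edges first. The source $s$ is the first vertex of its path. The distance of an original vertex is that of the last vertex of its path.

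This takes $O(n+m)$ time. The new graph has $N\le 2m$ vertices, all reachable from $s$, and $\log N=O(\log n)$. Its in- and out-degrees are at most 2, and its zero-weight edges form an acyclic graph. Write $d(v)$ for distances in this graph. Once they are known, a search along tight edges gives a shortest-path tree.

**Parameters.** Take the smallest positive weight as the unit of length. Let $H$ be the least integer with $2^H>Nr$, found by doubling. If this takes more than $N$ doublings, then $\log N=O(\log\log nr)$ and Dijkstra's algorithm already meets the bound. So assume $H\le N$.

Let $L=2^\lambda$ be the least power of two that is at least $\max(H+1,L_0)$. Here $L_0$ is an absolute constant, fixed in Lemma 10. Put
$$S=4L^3,\qquad \kappa=5\lambda+3 .$$
Then $\lambda=O(\log\log nr)$, and our goal is time $O(N\lambda^3)$. We tabulate the lengths $2^0,\dots,2^{H+\kappa}$. Subtraction is simulated by storing $x-y$ as the pair $(x,y)$.

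**Rounding thresholds.** Let $\nu(i)$ be the exponent of the largest power of two dividing $i$. For integers $0\le\ell<j$, let $\mu(\ell,j)$ be the integer in $(\ell,j]$ that maximizes $\nu$. It is unique, because between two integers with equal $\nu$ lies one with larger $\nu$.

Call $i$ a *prefix* of $j$ if $1\le i\le j$ and $i=\mu(i-1,j)$.

**Lemma 2.**

- (a) If $i=\mu(\ell,j)$ and $\ell\le\ell'<i\le j'\le j$, then $i=\mu(\ell',j')$. In particular, $i$ is a prefix of $j'$.
- (b) If $i$ is a prefix of $j$ and $\ell<i$, then $\mu(\ell,i)=\mu(\ell,j)$. In particular, a prefix of $i$ is a prefix of $j$.
- (c) Along a sequence of pairs $\ell<j<L$ in which $\ell$ never decreases and $j$ never increases, $\mu(\ell,j)$ changes fewer than $\lambda$ times.

*Proof.* (a) A maximizer remains one on every subinterval containing it. (b) Every integer in $(i,j]$ has smaller $\nu$ than $i$. (c) The intervals are nested, so each change strictly decreases $\nu(\mu(\ell,j))\in\{0,\dots,\lambda-1\}$. ∎

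## 3. An order coarser than Dijkstra's

An *offer* is a pair $(v,\tau)$, where $v$ is unsettled and $\tau$ is the length of a walk from $s$ to $v$. Initially the only offer is $(s,0)$.

To *settle* $v$ by $(v,\tau)$, we output $\tau$, delete all offers at $v$, and create the offer $(y,\tau+w(v,y))$ for each edge to an unsettled $y$. At most $2N+1$ offers are ever created.

Each unsettled vertex has two integers $\ell(v)\ge0$ and $\pi(v)$. We maintain:

> **(C)** If $(v,y)$ is an edge between unsettled vertices and $w(v,y)<2^{\ell(v)}$, then $(\ell(v),\pi(v))\le(\ell(y),\pi(y))$ lexicographically.

Initially $\ell\equiv0$, and $\pi$ is a topological numbering for the zero-weight edges.

The *deadline* $D(v,\tau)$ is the least multiple of $2^{\ell(v)}$ strictly greater than $\tau$. Define
$$\operatorname{rank}(v,\tau)=\big(D(v,\tau),\ \ell(v),\ \pi(v),\ \tau\big),$$
ordered lexicographically. For fixed $v$, the rank is strictly increasing in $\tau$.

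**Lemma 3.** Suppose that (C) holds and all outputs so far are correct.

- (a) For an edge $(v,y)$ of weight $w$ between unsettled vertices, $\operatorname{rank}(v,\tau)\le\operatorname{rank}(y,\tau+w)$.
- (b) For every unsettled $v$, some offer has rank at most $\operatorname{rank}(v,d(v))$.
- (c) An offer $(v,\tau)$ of minimum rank has $\tau=d(v)$.

*Proof.* (a) If $w\ge2^{\ell(v)}$, then $D(y,\tau+w)>\tau+w\ge D(v,\tau)$. Otherwise (C) gives $\ell(y)\ge\ell(v)$, hence $D(y,\tau+w)\ge D(v,\tau)$. The remaining coordinates are ordered by (C) and $w\ge0$.

(b) On a shortest path to $v$, let $x$ follow the last settled vertex. Take $x=s$ if there is none. The offer $(x,d(x))$ exists. Apply (a) along the rest of the path.

(c) By (b), $\operatorname{rank}(v,\tau)\le\operatorname{rank}(v,d(v))$, so $\tau\le d(v)$. ∎

The algorithm always settles by an offer of minimum rank. Raising $\ell(v)$ reduces the precision to which offers at $v$ must be located.

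## 4. The algorithm

### 4.1 Windows and the main loop

A *window of height $h$* is an interval $[a,a+2^h)\subseteq[0,2^H)$, where $h\ge0$ and $a$ is a multiple of $2^h$. Its *level* is $j=h-\kappa-1$.

The *agenda* is a list of consecutive windows covering $[\mathit{now},2^H)$. Initially it is the single window $[0,2^H)$. An agenda window with right endpoint $b$ has a *due list* for $b$. It also has a *bucket* for each of its subwindows $[b-2^g,b)$, including itself. Buckets hold loose offers and groups, which are defined below.

**Main loop.** File the offer $(s,0)$ as in §4.3. While the agenda is nonempty, let $F$ be its first window and $b$ its right endpoint.

- If some bucket with right endpoint $b$ is nonempty, let $I$ be the largest window with such a bucket. Replace $F$ by $I$ and run Open$(I)$. This empties the bucket of $I$ and replaces $I$ by its two halves.
- Otherwise remove $F$, so that $\mathit{now}=b$, and run Settle$(b)$.

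**Settle$(b)$.** While the due list of $b$ is nonempty, settle by its offer of minimum rank, file the new offers, and clean up (§4.3).

Two properties follow directly from these rules.

**(A1)** From left to right along the agenda, heights never decrease and the values $\nu(b)$ of the right endpoints strictly increase. So the agenda has at most $L$ windows.

**(A2)** The windows opened between Open$([a,b))$ and Settle$(b)$ are proper subwindows of $[a,b)$. Those opened later lie to its right. So the opened windows containing a given point are opened in order of strictly decreasing height.

### 4.2 The search structure

**Nodes.** A *node* is a pair $(v,i)$ with *scale* $1\le i\le H$. It represents a visit to $v$ by a search along edges of weight less than $2^i$. It is *live* if $v$ is unsettled and $\ell(v)<i$. Only live nodes are created. A node that stops being live never becomes live again.

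**Blobs.** The existing nodes are partitioned into *blobs*. The nodes of a blob have a common scale $i$, and their vertices induce a strongly connected subgraph on the edges of weight less than $2^i$.

Each blob has a *top* node and a list of *pending* edges. A new node $(v,i)$ forms its own blob, whose pending edges are the out-edges of $v$ of weight less than $2^i$. A blob is *large* if it has at least $L$ nodes.

**Pointers.** Each node has at most one outgoing *pointer*. Every non-top node points into its own blob, and these pointers lead to the top. A top has no pointer or points into another blob. Every pointer from scale $i$ leads to a scale that is a prefix of $i$, so scales never increase along pointers.

**Groups.** A pointer is *solid* or *dashed*. The solid pointers form a forest, directed toward the roots, whose trees are the *groups*. A blob may be spread over several groups.

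A group is *hot* or *cold*. Outside Open, all groups are cold. A new node forms a hot group by itself.

**Attached offers.** An offer $(v,\tau)$ is either *loose* or *attached* to a live node $(v,i)$. An attached offer has *horizon* $\tau+2^{i+\kappa}$. The *key* of a group is the least horizon of its offers, or $\infty$ if it has none.

### 4.3 Filing and cleaning up

**Filing a loose offer $(v,\tau)$.** If $\tau$ lies in an agenda window of height greater than $\ell(v)$, put the offer in that window's bucket. Otherwise put it on the due list of $D(v,\tau)$.

**Deferring $(v,\tau)$ from scale $i$.** This is done only when the agenda window $J$ containing $\tau$ has right endpoint $c\le\tau+2^{i+\kappa}$. If $J$ has height greater than $i+\kappa$, put the offer, now loose, in the bucket of $[c-2^{i+\kappa},c)$. That window contains $\tau$. Otherwise file it as a loose offer.

In either case, a bucket that receives the offer has level less than $i$.

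**Filing a group.** A group without offers goes in no bucket. Otherwise let $J$ be the agenda window containing its key. If some attached offer has $\tau$ to the left of $J$, detach it, defer it from the scale of its node, and start again. If there is no such offer, put the group in the bucket of $J$.

**Cleaning up.** After a vertex is settled or its $\ell$ increases:

1. Detach the offers of nodes that are no longer live. If their vertex is unsettled, file them as loose offers.
2. Delete every blob without a live node, together with all pointers into and out of its nodes.
3. File the affected cold groups, or their remaining pieces, again. Pieces of hot groups remain hot.

None of these rules puts anything in a bucket of height 0. Hence every opened window can be halved.

### 4.4 Opening a window

To *activate* a cold group in which some nodes are marked, find its maximal subtrees with no marked node. Make the pointer of each such subtree's root dashed, and file the subtree as a cold group. Each such cut is a *trim*. The rest of the group becomes hot.

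To *wake* a node $z$ whose group is cold, activate the group with only $z$ marked. Waking a node of a hot group does nothing.

**Open$(I)$**, for $I=[a,b)$ of height $h$ and level $j$:

1. Activate every group in the bucket of $I$, marking the nodes that carry an offer with horizon less than $b$. All cold groups now have key at least $b$.
2. Perform the following two steps, in any order, until neither applies.
   - *Examine an offer.* Remove a loose offer $(v,\tau)$ from the bucket of $I$. If $\ell(v)\ge j$, set it aside. Otherwise let $i=\mu(\ell(v),j)$. If $\tau+2^{i+\kappa}\ge b$, defer the offer from scale $i$. If not, create $(v,i)$ if necessary, wake it, and attach the offer to it.
   - *Advance a group.* Run Advance$(Q)$ on a hot group $Q$ that has key less than $b$, has fewer than $L$ nodes, and whose root is not the top of a large blob.
3. Replace $I$ by its halves. File the offers that were set aside. Make all hot groups cold and file them.

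**Advance$(Q)$**, where $Q$ has root $\rho$ of scale $i$:

1. If $\rho$ has no pointer, it is the top of a blob $B$. Call a pending edge $(v,y)$ of $B$ *useless* if $(v,i)$ is not live, or $y$ is settled, or $\ell(y)\ge i$, or $(y,i)\in B$. Discard useless edges from the front of the list.
   - If the list becomes empty, **close** $B$. For all live $(v,i)\in B$, set $\ell(v)=i$ and set $\pi(v)$ to one common value, one less than the smallest value used so far. Clean up and return.
   - Otherwise let $(v,y)$ be the first edge, and leave it on the list. Give $\rho$ a dashed pointer, *for this edge*, to the node $(y,\mu(\ell(y),i))$. Create that node if necessary.
2. Let $z$ be the target of $\rho$'s pointer.
   - If $z\in Q$, the pointer closes a cycle. **Merge** the blobs on the cycle and concatenate their lists. Delete $\rho$'s pointer and make $\rho$ the top.
   - If $z\notin Q$, **link**: wake $z$ and make $\rho$'s pointer solid. If the resulting group has more than $S$ nodes, split it.

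To **split** a group, find the lowest node whose subtree contains more than half of the group. Make the pointer of its largest child dashed. Both parts remain hot.

## 5. Correctness

**Lemma 4.** The properties stated in §4.2 are maintained. Moreover:

- (a) Every blob has at most $L^2$ nodes, and a large blob is never merged again.
- (b) After a pointer from scale $i$ has been created for an edge, another one from scale $i$ is created for that edge only after the first target has been deleted.
- (c) Between steps, every group has at most $S$ nodes. A split cuts off at least $L^2$ nodes and at most half of the group.

*Proof.* Scales never increase along pointers, so the blobs on a cycle have the same scale $i$. The cycle passes through their tops, whose pointers were created for edges of weight less than $2^i$. Thus the union of these blobs is strongly connected. After the merge, all its pointers lead to $\rho$.

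(a) The top of a large blob never receives a pointer, so it lies on no cycle. A merge therefore joins fewer than $L$ blobs, each with fewer than $L$ nodes.

(b) The blob holding the edge $(v,y)$ must first have a top without a pointer again. This happens only if the target is deleted, or if the blob is merged along a cycle through the first pointer. In the second case the target is $(y,i)$ and joins the blob, so the edge is useless from then on.

(c) By (b), at most $2L$ pointers enter any node. A group being split has between $S$ and $S+L$ nodes. The chosen node has at least $2L^3$ proper descendants, so its largest child has a subtree of at least $L^2$ nodes. That subtree is at most half of the group, by the choice of the node. Both parts have at most $S$ nodes. ∎

**Lemma 5.** Filing is well defined, (C) always holds, and every output is correct. Moreover, outside Settle:

> **(P)** If $v$ is unsettled and $\mathit{now}$ is a multiple of $2^{\ell(v)}$, then $d(v)\ge\mathit{now}$.

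*Proof.* We argue by induction over the execution.

*Invariant (C).* Only closing a blob $B$, of scale $i$ say, changes $\ell$ or $\pi$. It raises the pairs $(\ell,\pi)$ of the updated vertices. So edges entering them from other vertices still satisfy (C).

Now let $v$ be updated, and let $(v,y)$ have weight less than $2^i$, with $y$ unsettled. This edge was discarded because $\ell(y)\ge i$ or $(y,i)\in B$. So either $y$ is updated together with $v$, or $\ell(y)\ge i$ and $\pi(y)$ is an older, larger value. In both cases (C) holds.

*Offers not on due lists have $\tau\ge\mathit{now}$.* An offer in a bucket, whether loose or in a group, has $\tau$ at least the left endpoint of that bucket. The main loop never moves $\mathit{now}$ past the left endpoint of a nonempty bucket.

Consequently, during Open$(I)$, an attached offer with horizon less than $b$ has both $\tau$ and its horizon in $I$. Its scale $i$ satisfies $2^{i+\kappa}<2^h$, that is, $i\le j$. Since scales do not increase along pointers, Open$(I)$ closes only blobs of scale at most $j$.

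*Due lists.* Suppose $(v,\tau)$ is sent to the due list of $D=D(v,\tau)$, and put $W=[D-2^{\ell(v)},D)$. Either $W$ contains the agenda window containing $\tau$, or $\tau<\mathit{now}$. The second case occurs only for a new offer during Settle, and then $D\ge\mathit{now}$ by Lemma 3(a).

In neither case is $W$ a proper subwindow of an agenda window. Intersecting windows are nested, so $D$ is not interior to an agenda window. Hence $D$ is a right endpoint on the agenda or the endpoint being settled, and its due list exists.

Every agenda window ending by $D$ lies inside $W$ or precedes one that does. By (A1), its height is at most $\ell(v)$. So until Settle$(D)$ ends, only blobs of scale less than $\ell(v)$ are closed. The offer's rank therefore does not change while it is on the list.

*Conclusion.* During Settle$(b)$, the offers on the due list of $b$ have deadline $b$, and all others have later deadlines. The chosen offer has minimum rank among all offers, and Lemma 3(c) shows that the output is correct.

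Outside Settle, every deadline exceeds $\mathit{now}$. By Lemma 3(b), $D(v,d(v))>\mathit{now}$ for every unsettled $v$. This implies (P). ∎

When the agenda is empty, no offers remain. By Lemma 3(b), every vertex is then settled. Termination follows from the counts below, which apply to every initial segment of the execution.

## 6. Counting operations

A node is *active in $I$* if it belongs to a hot group at some moment of Open$(I)$.

**Lemma 6.** Let $z$ be active in $I=[a,b)$, of level $j$.

- (a) The scale of $z$ is a prefix of $j$.
- (b) Every node $(v,i')$ in the blob of $z$ has $d(v)<b$. If that node is live, then $d(v)\in I$.
- (c) The node $z$ is deleted by the end of Settle$(b)$. Hence the windows in which $z$ is active are nested, and there are at most $L$ of them.

*Proof.* Consider the step in which $z$ becomes active. In that step there is a pointer path of at most $S+L$ nodes to $z$ from a node $(x,i)$ that carries, or is receiving, an offer $(x,\tau)$ with horizon less than $b$. For step 1 of Open and for attachments, the path lies in one group. For Advance, it passes through $Q$ and then through the group of the pointer's target.

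(a) The offer was attached in a window $I_0$ containing its horizon, and $i$ was a prefix of the level of $I_0$. By (A2), $I\subseteq I_0$. Also $i\le j$, as shown in the proof of Lemma 5. By Lemma 2(a), $i$ is a prefix of $j$. By Lemma 2(b), so is every scale along the path.

(b) The path meets at most $S+L$ blobs. Each is strongly connected and has at most $L^2$ nodes. So $v$ is reachable from $x$ by at most $(S+L)L^2<2^\kappa$ edges, each of weight less than $2^i$. Therefore
$$d(v)\le\tau+2^{i+\kappa}<b .$$
Merges preserve this bound, since they join only blobs of active nodes. If $(v,i')$ is live, then $\ell(v)<i'\le j$, and (P) gives $d(v)\ge a$.

(c) Until Settle$(b)$, the blob of $z$ grows only in $I$ and its subwindows. So all its vertices keep satisfying $d(v)<b$. After Settle$(b)$, a live node $(v,i')$ in it would have $d(v)\ge b$ by (P). Hence it has no live node and has been deleted. The last sentence follows from (A2). ∎

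A *basic event* is the creation or deletion of a node or pointer, or the attachment or detachment of an offer.

**Lemma 7.** At most $N\lambda$ nodes are created. There are $O(N\lambda)$ basic events and $O(N\lambda)$ examinations of offers.

*Proof.* *Nodes.* Suppose a node of $y$ is created in a window of level $j$. By Lemma 6(b), the window contains $d(y)$. The node's scale is $\mu(\ell(y),j)$; for a pointer target this uses Lemmas 6(a) and 2(b).

Over all such creations, $j$ never increases, by (A2), and $\ell(y)$ never decreases. Lemma 2(c) allows at most $\lambda$ scales. A deleted node is not live, so it is never created again.

*Pointers.* Suppose a pointer from scale $i$ to scale $i'$ is created for the edge $(v,y)$, in a window of level $j$. By Lemma 6(b), this window contains both $d(v)$ and $d(y)$. As above, $i'=\mu(\ell(y),j)$.

The node $(v,i)$ was created with $i=\mu(\ell_0,j_0)$, where $\ell_0\le\ell(v)<i\le j\le j_0$. Lemma 2(a) gives $i=\mu(\ell(v),j)$. By Lemma 2(c), the pair $(i,i')$ takes at most $2\lambda$ values for this edge. By Lemma 4(b), no pair is used twice.

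*Offers.* The windows in which $(v,\tau)$ is examined all contain $\tau$, so their levels never increase. Suppose an examination computes a scale $i$. The offer returns to a bucket only by being deferred, after which $j<i$, or by its node ceasing to be live, after which $\ell(v)\ge i$. So the computed scales are distinct, and by Lemma 2(c) there are at most $\lambda$ of them.

If the offer is first set aside at height $h_0$, then $\ell(v)\ge h_0-\kappa-1$. Afterwards it visits only buckets of strictly decreasing heights, all greater than $\ell(v)$. So it is set aside at most $\kappa+1$ times. ∎

It follows that there are also $O(N\lambda)$ merges, closings and discarded edges. It remains to count the operations on groups. Let $X$ be the number of links and $\sigma$ the number of splits.

**Lemma 8.** $\sigma\le X/L$.

*Proof.* Consider $\sum_Q\max(0,|Q|-3L^3)$, summed over all groups. It starts at zero. Only links increase it, each by less than $L$. By Lemma 4(c), each split decreases it by at least $L^2$. ∎

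**Lemma 9.** Over all calls to Open, step 3 makes $O(N\lambda+\sigma)$ groups cold.

*Proof.* A hot group that cannot be advanced is of one of three kinds.

- *It has at least $L$ nodes.* Each of the at most $N\lambda$ nodes is active in at most $L$ windows. So this happens at most $N\lambda$ times.
- *Its root is the top of a large blob.* By Lemma 4(a), at most $N\lambda/L$ large blobs ever exist. Each top is active in at most $L$ windows.
- *Its key is at least $b$.* Between steps, the number of such hot groups grows only through splits and basic events, by $O(1)$ each. ∎

The next lemma is the core of the analysis.

**Lemma 10.** The total number of links, trims, and activations in step 1 of Open is $O(N\lambda^2)$.

*Proof.* The *last window* of a node is the most recent window in which it was active. Its *stamp* is the height of that window. All nodes of a group have the same stamp.

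During Open$(I)$, hot groups have stamp $h$. By Lemma 6(c) and (A2), the last window of a cold group properly contains $I$, so its stamp exceeds $h$. In particular, stamps only decrease.

**A distance between heights.** Let $\delta(h,h')$ be the least $p\ge0$ with $\lfloor h/2^p\rfloor=\lfloor h'/2^p\rfloor$. It is at most $\lambda$, and it does not decrease when the smaller argument is lowered. If $h\le h''\le h'$ and $h<h'$, then
$$\delta(h,h'')+\delta(h'',h')\le2\delta(h,h')-1.\tag{1}$$
To see this, put $p=\delta(h,h')\ge1$. Both terms on the left are at most $p$. The integers $\lfloor h/2^{p-1}\rfloor$ and $\lfloor h'/2^{p-1}\rfloor$ are consecutive, so $\lfloor h''/2^{p-1}\rfloor$ equals one of them. Thus one term is at most $p-1$.

**Waiting groups.** Call a cold group *waiting* if its root was cut off by a trim, has not been active since, and still has its pointer. The target of that pointer was active in the window of the trim, so its stamp is smaller than the group's.

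A waiting group is never activated in step 1. Indeed, if the trim occurred in $[a',b')$, the group's key is at least $b'$, and keys of cold groups never decrease. Its bucket is therefore opened only after Settle$(b')$. By then the pointer's target has been deleted, by Lemma 6(c).

**The potential.** For a node $z$, let $c(z)$ be the number of solid pointers entering it. Let $f(z)$ be the number of its offers whose horizon lies in its last window. Activation never increases $f(z)$. Put
$$\beta=\sum_z\max\big(0,\ c(z)+f(z)-1\big).$$

For a group $Q$, let $h_Q$ be its stamp. Let $t_Q$ be the stamp of the target of its root's pointer, with $t_Q=h_Q$ if there is no pointer. Define
$$\varphi(Q)=\begin{cases}\lambda-\delta(t_Q,h_Q)&\text{if }Q\text{ is waiting},\\ \lambda+2+\delta(h_Q,t_Q)&\text{if }Q\text{ is hot},\\ 2\lambda+3&\text{otherwise},\end{cases}$$
and
$$\Phi=(\lambda+1)\beta+\sum_Q\varphi(Q).$$

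Initially $\Phi=0$, and always $\Phi\ge0$. A basic event, a split, or making a hot group cold raises $\Phi$ by $O(\lambda)$. An activation lowers some stamps to the current height. This cannot raise $\varphi$ for any other group whose root points to one of those nodes.

We now check the remaining operations. In each, $k$ is the number of trims performed and $k'=\max(0,k-1)$.

*Activation in step 1.* The group is not waiting, so its $\varphi$ drops by at least 1. Every node that stays in it still has $c+f\ge1$. So each trim lowers $\beta$ by at least 1, while creating a waiting group with $\varphi\le\lambda$. Hence $\Delta\Phi\le-1-k$.

*Waking a node $z$ in a cold group of stamp $h'$.* Only the path from $z$ to the root stays in the group. Afterwards $c(z)+f(z)=0$, and every other node of the path has $c+f=1$. So $\beta$ drops by at least $k'$. Each trimmed group has $\varphi=\lambda-\delta(h,h')$. The change in $(\lambda+1)\beta$, plus the potential of the trimmed groups, is therefore at most
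$$\lambda-\delta(h,h')-k'.\tag{2}$$
In particular, waking a node for an attachment has $\Delta\Phi\le O(\lambda)-k$. We charge the $O(\lambda)$ term to the attachment.

*Linking $Q$ to a node $z$ in a group $Q'$.* There are three cases.

1. *$Q'$ is hot.* Then $\beta$ rises by at most 1, and $\varphi(Q)\ge\lambda+2$ disappears. So $\Delta\Phi\le-1$.

2. *$Q'$ is cold and not waiting.* Waking $z$ contributes (2), and giving $z$ one child does not change $\beta$. The term $\varphi(Q')=2\lambda+3$ disappears. The combined hot group has potential at most $\varphi(Q)+\lambda$. So $\Delta\Phi\le-1-k'$.

3. *$Q'$ is waiting.* Put $h'=h_{Q'}$ and $h''=t_{Q'}$, so that $h\le h''<h'$. Before the link,
$$\varphi(Q)=\lambda+2+\delta(h,h'),\qquad\varphi(Q')=\lambda-\delta(h'',h').$$
The combined group has potential $\lambda+2+\delta(h,h'')$. Adding (2) and using (1),
$$\Delta\Phi\le\delta(h,h'')+\delta(h'',h')-2\delta(h,h')-k'\le-1-k'.$$

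**Summing up.** Let $Y$ be the quantity in the lemma. Since $1+k\le2(1+k')$, the bounds above together with Lemmas 7 and 9 give
$$Y\le C\lambda(N\lambda+\sigma)$$
for an absolute constant $C$ that does not depend on $L_0$. By Lemma 8, $\sigma\le Y/L$. Choose $L_0$ so that $C\lambda/L\le1/2$ whenever $L\ge L_0$. Then $Y\le2CN\lambda^2$. ∎

Every call to Open examines an offer or activates a group in step 1. The number of calls to Settle is at most one more than the number of calls to Open. Groups are filed only after a trim, after a basic event, or in step 3 of Open.

Altogether the algorithm performs $O(N\lambda^2)$ operations, of which $O(N\lambda^2/L)$ are splits.

## 7. Implementation

We show that a split takes $O(L\lambda)$ time and that every other operation takes $O(\lambda)$ amortized time.

**Agenda.** Keep it as a stack in an array. Each entry stores its height, its right endpoint $b$, and the integer $\nu(b)$. The midpoint of a window of height $h$ has $\nu=h-1$, so no bits of a real number are ever read.

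By (A1), binary search finds in $O(\lambda)$ time the window containing a given value. It also finds the first endpoint $b>\tau$ with $\nu(b)\ge\ell(v)$, which identifies the required due list. During Settle, the endpoint being settled is included in this search. The nonempty buckets of each endpoint are doubly linked lists, held in a balanced tree indexed by height.

**Nodes and blobs.** Each vertex lists its at most $\lambda$ nodes, and $\mu$ is computed with $O(\lambda)$ shifts. Each blob stores its members, its top, its pending edges and its number of live nodes.

A merge walks around the cycle from top to top, and relabels the members of all blobs but the largest. Blobs have at most $L^2$ nodes, so each node is relabeled $O(\lambda)$ times.

**Groups.** Store the Euler tour of each group, as a parenthesis sequence, in a balanced search tree supporting split and join. Links and cuts take $O(\log S)=O(\lambda)$ time. The standard counts and prefix-sum minima on this sequence give roots, subtree sizes, preorder positions, lowest common ancestors and level ancestors in $O(\lambda)$ time (see [12]).

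Let the *value* of a node be the least horizon of its offers, or $\infty$ if it has none. We maintain three more aggregates: the least $\tau$, the least value, and the greatest value of a leaf of the group. The first two suffice for filing and for keeping a list of the groups that can be advanced.

During an activation, the marked nodes are those of value less than $b$. To wake $z$, we temporarily give it value $-\infty$. We then repeat the following while the third aggregate reports an unmarked leaf $x$:

1. Find the nearest marked nodes before and after $x$ in preorder. At least one exists.
2. Take the deeper of their lowest common ancestors with $x$. Subtrees are preorder intervals, so this is the lowest ancestor of $x$ whose subtree contains a marked node.
3. Trim its child in the direction of $x$.

This costs $O(\lambda)$ per trim, plus $O(\lambda)$ per activation.

For a split, every subtree with more than half of the nodes contains the middle node in preorder. Binary search among that node's ancestors finds the lowest such subtree in $O(\lambda^2)$ time. Scanning its at most $2L$ children takes $O(L\lambda)$ time.

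**Due lists.** During Settle$(b)$ we need the minimum of $(\ell,\pi,\tau)$ on the list. By Lemma 3(a), this minimum never decreases. Keep the offers in a balanced tree of lists indexed by $\ell$, and process the values of $\ell$ one at a time.

For the current $\ell$, keep the occurring values of $\pi$ in a van Emde Boas queue [6]. These values lie in a range of $O(N\lambda)$ integers. One queue, initialized once in $O(N\lambda)$ time, serves the whole execution. Each of its operations costs $O(\log\log(N\lambda))=O(\lambda)$, because $L>H\ge\log_2N$.

Fewer than $L$ vertices share a value of $\pi$, because large blobs are never closed. A balanced tree orders their offers by $\tau$ in $O(\lambda)$ time per operation.

**Total.** The time after preprocessing is
$$O(N\lambda^2)\cdot O(\lambda)+O(N\lambda^2/L)\cdot O(L\lambda)=O(N\lambda^3).$$
Since $N\le2m$ and $\lambda=O(\log\log nr)$, this and Lemma 5 prove Theorem 1. ∎
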